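\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{fact}[definition]{Fact}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\lr}{\leftrightarrow}

\title{Critical Percolation in Two-Dimensional Small-World Graphs:\\ Sak's Crossover at $\alpha=91/24$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{two-dimensional power-law small-world graph} is a planar lattice in which nodes at distance $L$ are also joined by a \emph{bridge} with probability $\beta/L^{\alpha}$. A basic question is for which $\alpha$ the bridges change the behaviour of percolation, and hence of an epidemic, at its threshold. Sak's criterion (1973) predicts that they do so only for $\alpha<91/24$, while recent simulations place the crossover at $\alpha=4$.

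We prove that Sak's value is correct for site percolation on the triangular lattice with sparse bridges.
\begin{itemize}
\item If $\alpha>91/24$ and $\beta$ is a small enough constant, then every critical $m$-point connection probability is asymptotic to $\kappa^m$ times its value without bridges, for one constant $\kappa$. In particular the two-point exponent is $5/24$ and the scaling limits are conformally covariant.
\item If $2<\alpha<91/24$, then for every $\beta>0$ the averaged critical two-point function decays with a strictly larger exponent.
\end{itemize}
The second statement adapts a bound of Hutchcroft. The first is our main result. It rests on a convergent renormalization group around critical planar percolation.
\end{abstract}

\section{Introduction}\label{sec:intro}

Percolation with parameter $p$ keeps each node, or each edge, of a graph independently with probability $p$. If the graph records contacts among people, the components that remain are the possible outbreaks of an SIR epidemic. A standard model of such contacts is Kleinberg's small-world graph~\cite{Kle}: a planar lattice together with random \emph{bridges} whose probability decays as the power $\alpha$ of their length.

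Becchetti, Clementi, Pasquale, Trevisan and Ziccardi~\cite{BCPTZ} studied how the epidemic depends on $\alpha$ when the lattice is a cycle. They showed that bridges allow a large outbreak for $\alpha\in(0,1)\cup(1,2)$, and that for $\alpha>2$ all outbreaks are logarithmic, as on the bare cycle. We ask where the bridges stop mattering in two dimensions. The obvious guess is $\alpha=4$. Below that value the length of a bridge has infinite variance, and distances in supercritical long-range percolation are polylogarithmic~\cite{Bis}.

Unlike the cycle, a planar lattice has an epidemic threshold of its own, and at the threshold a different answer is expected. A large critical planar cluster of diameter $r$ has about $r^{91/48}$ nodes. Two of them, at distance $r$, are therefore joined by about $r^{91/24-\alpha}$ bridges. This suggests a crossover at $\alpha=91/24$, which is \emph{Sak's criterion}~\cite{Sak} for planar percolation. In the usual parametrization $\alpha=2+\sigma$, it reads $\sigma=43/24$.

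This count ignores the main difficulty. Short bridges destroy planarity and duality, and about $\beta r^{3/4}$ of them are pivotal at scale $r$. To reach the new threshold one must lower $p$, and then show that two diverging effects cancel in law at all scales. We prove this cancellation in the following model.

\begin{definition}[2-D power-law small-world graphs]\label{def:model}
Let $\T$ be the triangular lattice with unit edges, let $\T_n=\T/n\T$, and let $\T_\infty=\T$. For $\alpha>2$ and $\beta\in(0,1]$, the graph $\mathcal{SW}_2(n,\alpha,\beta)$ is obtained from $\T_n$ by joining each pair of non-adjacent sites $x,y$ by a bridge, independently, with probability $\beta\, d(x,y)^{-\alpha}$. Here $d$ is the Euclidean distance.
\end{definition}

Each site is then \emph{open} with probability $p$, independently, and \emph{clusters} are the components of the subgraph induced by the open sites. Percolating the bridges as well would only change $\beta$. We write $p_c=p_c(\alpha,\beta)$ for the threshold at which an infinite cluster appears when $n=\infty$.

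Section~\ref{sec:contr} states the results and Section~\ref{sec:related} discusses earlier work. Section~\ref{sec:prelim} collects the tools. Sections~\ref{sec:above} and~\ref{sec:below} treat the two sides of the crossover. Four auxiliary lemmas are proved in the appendix.

\section{Our Contribution}\label{sec:contr}

Let $\tau(x_1,\dots,x_m)$ be the probability that $x_1,\dots,x_m\in\T_n$ lie in one cluster. Let $\tau^0$ be the same probability for critical site percolation on $\T_n$, that is, with no bridges and $p=1/2$.

\subsection*{Our results}

\begin{theorem}[Case $\alpha>91/24$]\label{thm:main}
For every $\alpha>91/24$ there is $\beta_0>0$ such that, for every $\beta\le\beta_0$, there is $\kappa\in[1/2,2]$ with the following property. Let $p=p_c$, $m\ge2$ and $\delta\in(0,1]$. Then
\[
\tau(x_1,\dots,x_m)=\big(\kappa^m+o(1)\big)\,\tau^0(x_1,\dots,x_m)\qquad\text{as }N\to\infty,
\]
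uniformly over $n\in[N,\infty]$ and over points whose pairwise distances lie in $[\delta N,N]$. Moreover $p_c=1/2-O(\beta)$.
\end{theorem}

In the plane this gives $\tau(x,y)=d(x,y)^{-5/24+o(1)}$. Camia~\cite{Cam} proved that the normalized functions $\tau^0$ have M\"obius covariant scaling limits, so the small-world graph has the same limits. For finite graphs we obtain the size of the largest critical outbreak.

\begin{corollary}\label{cor:size}
Under the same hypotheses there are $c,C>0$ and $M_n=n^{91/48+o(1)}$ such that the largest cluster $\cC_1$ of $\mathcal{SW}_2(n,\alpha,\beta)$ at $p_c$ satisfies $\PP(|\cC_1|>cM_n)\ge c$ and $\PP(|\cC_1|>AM_n)\le C/A^2$ for all $A>0$.
\end{corollary}

The value $91/24$ cannot be lowered.

\begin{theorem}[Case $\alpha<91/24$]\label{thm:below}
Let $2<\alpha<4$, $\beta\in(0,1]$, $n=\infty$ and $p=p_c$. Then $\sum_{d(0,x)\le r}\tau(0,x)=O(r^{\alpha-2})$. The same sum for $\tau^0$ is $r^{43/24+o(1)}$, so the conclusion of Theorem~\ref{thm:main} fails for every $\beta$ when $\alpha<91/24$.
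\end{theorem}

For bond percolation Theorem~\ref{thm:below} is due to Hutchcroft~\cite{H22}. We include a proof only because our model has random sites.

We do not treat large $\beta$ in Theorem~\ref{thm:main}, the borderline $\alpha=91/24$, or a lower bound matching Theorem~\ref{thm:below}. We use sites of the triangular lattice because the proof needs Smirnov's theorem.

\subsection*{Technical contribution: an overview}

We write the model exactly as critical planar percolation with a gas of signed \emph{defects}. Initially a defect is a bridge or a change of $p$ at one site. In each step we surround every defect by a much larger region, and remember only which boundary sites of the region are connected. This gives a gas of the same form at a scale $L$ times larger, with $L^2$ times as many defects per unit area. So each defect has to lose a factor better than $L^{-2}$.

A defect is felt only if two distinct clusters reach it. For a long bridge this costs one arm at each end, that is $L^{-5/24}$. The proportion of bridges that are still long after the step is $L^{2-\alpha}$. The product beats $L^{-2}$ exactly when $\alpha>91/24$.

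For a localized defect the cost is four arms, $L^{-5/4}$, which is not enough. The key estimate (Lemma~\ref{lem:response}) says that every defect with the rotational symmetry of the lattice acts like a multiple of a single site flip, up to an error $O(L^{-2.05})$. We prove it by growing the four interfaces as $\mathrm{SLE}_6$ curves. Their tips then form a Dyson Brownian motion whose slow modes are removed by the symmetry. The linearized step thus has one expanding direction, which we cancel by choosing $p$.

\section{Related work}\label{sec:related}

\subsection*{The crossover}

\paragraph{Predictions.} For spin systems, Fisher, Ma and Nickel~\cite{FMN} placed the crossover at $\sigma=2$. Sak~\cite{Sak} moved it to $\sigma=2-\eta$, where $\eta$ is the short-range two-point exponent. Our approach follows the physical picture of Behan, Rastelli, Rychkov and Zan~\cite{BRRZ}, who perturb the short-range fixed point. The criterion is still disputed. Liu, Xiao, Fan and Deng~\cite{LXFD} report large simulations of two-dimensional long-range bond percolation that support $\sigma=2$. Their model is not covered by our theorem. The theorem does show that a tail with $43/24<\sigma\le2$ need not change the critical behaviour.

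\paragraph{Rigorous results.} Above the upper critical dimension the crossover is at $\sigma=2$ for spread-out models~\cite{CS}. In low dimensions the known results concern the long-range side. Hutchcroft~\cite{H22} proved Sak's formula as an upper bound, and it is sharp for $\sigma<1$~\cite{BB,H24}. His work~\cite{H25} develops a detailed theory of the long-range regime, and describes the computation of the crossover value as apparently out of reach even in two dimensions. We know of no earlier proof that a planar percolation model with a power-law tail has the short-range exponents.

\subsection*{Techniques}

Exploring interfaces until four monochromatic faces remain is an idea of Garban, Pete and Schramm~\cite{GPS}. They prove mixing of the four-arm event at some polynomial rate, whereas we need a rate above $3/4$. The link between several radial SLE curves and Dyson Brownian motion is due to Cardy~\cite{Car}; see also Healey and Lawler~\cite{HL} and Zhan~\cite{Zhan}. Our norm on defects is modelled on the polymer norms of Brydges and Yau~\cite{BY}.

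\section{Model and Preliminaries}\label{sec:prelim}

\noindent\textbf{Notation.} We view sites as hexagons and write $|x-y|$ for the lattice distance. The set of sites within distance $r$ of $Z$ is $B(Z,r)$, and $B_r=B(\{0\},r)$. The boundary $\partial X$ consists of the sites of $X$ with a neighbour outside $X$. A \emph{rotation} is always by a multiple of $\pi/3$. Critical site percolation is denoted by $\PP^0$. We use the Harris, BK and Russo--Seymour--Welsh (RSW) inequalities freely.

\medskip\noindent\textbf{Critical planar percolation.} Let $\pi_1(r,R)$ be the $\PP^0$-probability that an open path crosses $B_R\setminus B_r$. Define $\pi_4$ and $\pi_6$ in the same way with four and six paths of alternating colours, and put $\pi_j(R)=\pi_j(1,R)$.

\begin{fact}[\cite{SW,LSW2,Nol}]\label{fact:arms}
We have $\pi_j(r,\rho)\pi_j(\rho,R)\asymp\pi_j(r,R)$, and $\pi_j(r,R)=(r/R)^{\xi_j+o(1)}$ as $R/r\to\infty$, with $\xi_1=5/48$, $\xi_4=5/4$ and $\xi_6=35/12$. The origin is pivotal for a crossing between opposite sides of $B_R$ with probability $\asymp\pi_4(R)$. A half-annulus with radii $r<R$ is crossed by two paths of opposite colours with probability $O(r/R)$, and by three alternating paths with probability $O(r^2/R^2)$.
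\end{fact}

\begin{fact}[\cite{Kes}, {\cite[Section 5]{GPS}}]\label{fact:ratio}
Let $\gamma,\gamma'$ be circuits around the origin, both treated as open. For fixed $\gamma$, the ratio $\PP^0(\gamma\lr\gamma')/\PP^0(0\lr\gamma')$ converges as the distance from $0$ to $\gamma'$ tends to infinity.
\end{fact}

\begin{fact}\label{fact:conf}
(a) Along simply connected lattice domains with two marked boundary points that converge in the Carath\'eodory sense, the exploration path in uniformizing coordinates converges, with its driving function, to chordal $\mathrm{SLE}_6$~\cite{Smi,CN7,KS}. This process is local, and up to a time change it agrees with radial $\mathrm{SLE}_6$ until it separates the two targets~\cite{LSW1}.

(b) The joint probabilities of crossing events in a bounded piecewise smooth region converge as the mesh tends to zero. The limits are invariant under conformal maps defined on a simply connected domain of the sphere that contains the closure of the region~\cite{CN6,GPS,GMQ}.
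\end{fact}

\noindent\textbf{Two tools for the model with bridges.} The next two statements are standard for bond percolation. Proofs for our model are in the appendix. The first holds for arbitrary independent bridge probabilities.

\begin{lemma}\label{lem:four}
$\tau(x_1,x_2,x_3,x_4)\le\frac2p\sum\tau(x_i,x_j)\tau(x_k,x_l)$, where the sum is over the three pairings.
\end{lemma}

\begin{lemma}\label{lem:sharp}
If $n=\infty$ and $p<p_c$, then $\sum_x\tau(0,x)<\infty$.
\end{lemma}

\noindent\textbf{States and defects.} A \emph{state} on a finite set $X$ is a set of open sites in $X$ together with a partition of them, called the wiring. Open sites are connected through lattice edges and through the wiring, which need not be planar. The \emph{reduction} of a state closes all sites of $X\setminus\partial X$, and wires two open sites of $\partial X$ if and only if they were connected inside $X$. It does not change connections between sites outside $X$.

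Let $O$ be a signed measure on states of $X$, with total variation norm $|O|$. For $Y\supseteq X$, let $\Pi_YO$ be the image under reduction on $Y$ of the product of $O$ with $\PP^0$ on $Y\setminus X$. We have $\Pi_{Y'}\Pi_Y=\Pi_{Y'}$ for $Y'\supseteq Y$, and we write $\Pi_R=\Pi_{B_R}$.

We call $O$ a \emph{defect} if its total mass is zero. If $O$ is a defect and $X\cap\partial Y=\emptyset$, then
\begin{equation}\label{eq:two}
|\Pi_YO|\le|O|\cdot\PP^0(\text{two distinct clusters of $Y\setminus X$ each touch both $X$ and $\partial Y$}).
\end{equation}
Indeed, off this event the reduced state does not depend on the state on $X$.

Let $\nabla$ be the defect ``open minus closed'' at the origin, and let $\Phi_R=\Pi_R\nabla/|\Pi_R\nabla|$. By \eqref{eq:two} and the pivotal estimate in Fact~\ref{fact:arms}, $|\Pi_R\nabla|\asymp\pi_4(R)$. Hence
\begin{equation}\label{eq:flip}
\Pi_R\Phi_r=\lambda(r,R)\,\Phi_R,\qquad\lambda(r,R)\asymp\pi_4(r,R).
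\end{equation}

\section{The case $\alpha>91/24$}\label{sec:above}

Theorem~\ref{thm:main} is obtained from three lemmas. The first concerns only planar percolation.

\begin{lemma}\label{lem:response}
There is an absolute constant $C$ with the following property. For every $L$, every $R$ large enough in terms of $L$, every $r\in[R/L,R]$ and every rotation-invariant defect $O$ on $B_r$,
\[
\dist(\Pi_RO,\R\Phi_R)\le C\,(r/R)^{2.05}\,|O|.
\]
\end{lemma}

To state the other two we define the renormalization map. We work on a finite torus, so that all sums are finite. Fix exponents
\[
\tfrac{43}{24}<s'<s<\alpha-2,\qquad 2<\omega<\min\{2.05,\ s'+\tfrac5{24}\}.
\]
The scales are $r_k=r_0L^k$ for $0\le k\le k_n$, where $k_n$ is the last index with $r_k\le n/10$. We will choose $L$ large, then $r_0$ large, then $\beta$ small. Constants never depend on $n$, $k$ or $\beta$.

\paragraph{Gases.} A \emph{label} is a non-empty set $Z\subseteq\T_n$. Its \emph{support} at scale $r$ is $B(Z,r)$. With $e$ ranging over the edges of a minimal spanning tree of $Z$, put
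\[
\Gamma_r(Z)=\prod_e(1+|e|/r)^s,\qquad\nu_r(Z)=1+\sum_e\min\{1,|e|/r\}.
\]
A \emph{gas} $K$ at scale $r$ assigns to each label $Z$ a defect $K(Z)$ on its support, covariantly under translations and rotations. It defines the signed measure
\begin{equation}\label{eq:gas}
\sum_{\{Z_i\}}\ \bigotimes_iK(Z_i)\otimes\PP^0 .
\end{equation}
The sum is over sets of labels with disjoint supports, and $\PP^0$ is placed on the remaining sites. The norm of the gas is
\[
\|K\|=\frac{r^2}{n^2}\sum_Z|K(Z)|\,\Gamma_r(Z).
\]

\paragraph{One step.} Let $R=Lr$. We first cut the gas into \emph{pieces}, each with a new label $Z^+$. If $\diam Z>R/10$, then $K(Z)$ is one piece and $Z^+=Z$. Otherwise $K(Z)$ is split into $|Z|$ equal pieces, with new labels $\{z\}$ for $z\in Z$. The new support $B(Z^+,R)$ contains the old one. A family of pieces is \emph{connected} if the intersection graph of its new supports is connected. Define
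\begin{equation}\label{eq:step}
K'(W)=\sum\Pi_{B(W,R)}\bigotimes_iO_i ,
\end{equation}
where the sum is over connected families of pieces $O_i$ with disjoint old supports and $\bigcup_iZ_i^+=W$. Then $K'$ is a gas at scale $R$. Grouping each term of \eqref{eq:gas} into connected families shows that the measures of $K$ and $K'$ differ only by reductions. Let $TK$ be the part of \eqref{eq:step} that comes from families of one piece. The map $T$ is linear, with norm at most $L^2$.

\paragraph{The initial gas.} Write the law of each site as its critical law plus $(p-\frac12)\nabla$. Write the law of each bridge as ``absent'' plus $\beta d(x,y)^{-\alpha}$ times ``present minus absent''. Expand the product, and give these elementary terms the labels $\{x\}$ and $\{x,y\}$. Group them into families that are connected through their supports at scale $r_0$. A present bridge wires its ends if both are open. After reduction, summing the families whose labels have union $W$ gives a defect $K_0(W)$. This is a gas at scale $r_0$, and we set $K_{k+1}=K_k'$.

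\begin{lemma}\label{lem:flow}
One can choose $L$, $r_0$ and $\beta_0$ so that the following holds. For each $\beta\le\beta_0$ there is $p_*=1/2+O(\beta)$, independent of $n$, at which $\|K_k\|\le C\beta2^{-k}$ for all $n$ and all $k\le k_n$.
\end{lemma}

\begin{lemma}\label{lem:points}
At $p=p_*$, the asymptotic formula of Theorem~\ref{thm:main} holds uniformly over finite $n\ge N$.
\end{lemma}

\subsection{The four-arm probability to second order}

We begin with the estimate behind Lemma~\ref{lem:response}. A \emph{marked ring} is a pair $H\subset D$ of simply connected unions of hexagons, with $B_r\subseteq H$ and $D\subseteq B_R$. Each of its two boundaries is divided by four marks into arcs that are alternately open and closed. Fill $D\setminus H$ with critical percolation. Let $Q(H,D)$ be the probability that the four interfaces from the outer marks end at the inner marks. Let $\bar Q(H,D)$ be its average over the six rotations of $H$.

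Let $\phi$ map $D$ conformally onto the unit disc, with $\phi(z)\sim z/\rad D$ at $0$. Let $\tilde\phi$ map the exterior of $H$ onto the exterior of the disc, with $\tilde\phi(z)\sim z/\capa H$ at $\infty$. Both $\rad D$ and $\capa H$ are positive. Put $t=\log(\rad D/\capa H)$. Let $\theta$ and $\vartheta$ list the arguments of the images of the outer and inner marks. They lie in the convex set
\[
\mathcal W=\{\theta_1<\theta_2<\theta_3<\theta_4<\theta_1+2\pi\},
\]
taken modulo a common shift by $2\pi$, with the arc $(\theta_1,\theta_2)$ open. Finally let
\[
\psi(\theta)=\prod_{j<k}\Big(\sin\frac{\theta_k-\theta_j}2\Big)^{1/3}.
\]
In this subsection and the next, $o(1)$ refers to $r\to\infty$ with $R/r$ bounded, and is uniform over marked rings.

\begin{lemma}\label{lem:hook}
There are absolute constants $c_*$, $t_0$ and $C$ such that, whenever $t\ge t_0$,
\[
\big|\bar Q(H,D)-c_*e^{-5t/4}\psi(\vartheta)\psi(\theta)\big|\le Ce^{-2.05t}+o(1).
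\]
\end{lemma}

\begin{proof}
Let $Q_t(\vartheta,\theta)$ be the scaling limit of $Q$ for the round annulus $\{e^{-t}<|z|<1\}$ with marks at angles $\vartheta$ and $\theta$. By Lemma~\ref{lem:ring}, this function is continuous, it tends to zero when two marks collide, and $Q(H,D)$ is within $o(1)$ of its value at the conformal type of $D\setminus H$. By Lemma~\ref{lem:dist}, that conformal type is $(t,\vartheta,\theta)+O(e^{-t})$.

\emph{Step 1: removing the distortion.} Let $g$ be the smallest of the eight gaps between consecutive marks, and let $\cE_t(\vartheta,\theta)=\min\{1,e^{-t}/g\}$. We claim that
\begin{equation}\label{eq:cont}
|Q(H,D)-Q_t(\vartheta,\theta)|\le Ce^{-1.24t}\,\cE_t(\vartheta,\theta)+o(1).
\end{equation}
All the events involved require four arms across the middle of the round annulus. These have probability at most $Ce^{-1.24t}$ and are independent of two collars along the boundary. This proves \eqref{eq:cont} when $g=O(e^{-t})$.

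Otherwise, move the marks one at a time. Moving a mark by $h\le g/10$ has no effect if a monochromatic half-circuit around the modified arc joins the two adjacent arcs. It therefore matters only if two arms of opposite colours cross a half-annulus with radii $h$ and $g/10$. This has probability $O(h/g)$.

To decrease $t$ by a small $h$, remove a half-disc of a suitable radius $\asymp\sqrt h$ at the midpoint of the longest outer arc. This matters only if three alternating half-plane arms go from the half-disc to a distance of order one, which has probability $O(h)$. Uniformizing the new domain moves the marks by $O(h)$, and that case has been treated. Taking $h=O(e^{-t})$ gives \eqref{eq:cont}.

\emph{Step 2: growing the interfaces.} Fix $u\in[0,1]$. Explore the four outer interfaces in turn, each time until $\log\rad D$ has dropped by $h/4$, and stop when the total drop is $u$. Here $D$ is continually replaced by the unexplored component of the origin. Abandon the exploration if a gap falls below $\eta$. The value of $Q$ is a martingale along the exploration, and it is at most $o_\eta(1)+o(1)$ when we abandon.

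By Fact~\ref{fact:conf}(a), each turn converges to a radial $\mathrm{SLE}_6$ increment. During the turn of curve $j$, the angles have generator $3\partial_j^2+\sum_{k\ne j}\cot\frac{\theta_k-\theta_j}2\,\partial_k$. Let $r\to\infty$, then $h\to0$, then $\eta\to0$. The angles converge to the diffusion, killed at collisions, whose generator is the average of these four:
\[
\mathcal L=\frac34\sum_k\partial_k^2+\frac14\sum_kb_k\,\partial_k,\qquad b_k(\theta)=\sum_{j\ne k}\cot\frac{\theta_k-\theta_j}2 .
\]
Let $P_u$ be its semigroup.

Explore the inner interfaces in the same way, until $\log\capa H$ has grown by $u'\in[0,1]$. Each turn takes place near one mark, so by locality the same limit applies. By Koebe's theorem the two explorations stay in fixed disjoint regions when $t_0$ is large, so they are independent. Applying \eqref{eq:cont} to the final ring gives
\begin{equation}\label{eq:markov}
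\big|Q(H,D)-(P_{u'}\otimes P_u)Q_{t-u-u'}(\vartheta,\theta)\big|\le Ce^{-1.24t}(P_{u'}\otimes P_u)\cE_t(\vartheta,\theta)+o(1).
\end{equation}
Lattice approximations of a round annulus show that \eqref{eq:markov} also holds with $Q_t(\vartheta,\theta)$ in place of $Q(H,D)$, and without the $o(1)$.

\emph{Step 3: the diffusion.} Put $\Sigma=\sum_{j\ne k}\sin^{-2}\frac{\theta_k-\theta_j}2$. We have $\partial_k\log\psi=b_k/6$, $\sum_k\partial_kb_k=-\Sigma/2$ and $\sum_kb_k^2=\Sigma-20$. Hence $\mathcal L\psi=-\frac54\psi$, and
\[
P_uf=e^{-5u/4}\,\psi\,\hat P_u(f/\psi),
\]
where $\hat P$ is the semigroup of $d\theta_k=\sqrt{3/2}\,dB_k+\frac12b_k\,du$. This is circular Dyson Brownian motion with parameter $4/3$. It has no collisions, and it is reversible for the probability measure $\mu\propto\psi^4d\theta$.

The mean of the four angles is a Brownian motion of variance $3u/8$, independent of the gaps. Its $\ell$-th Fourier mode decays at rate $3\ell^2/16$. A function invariant under rotation by $\pi/3$ contains only the modes $\ell\in6\mathbb Z$.

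Next, drive two copies with the same mean by the same noise, and let $\zeta$ be their difference. The derivative of $\cot(x/2)$ is at most $-1/2$ on $(0,2\pi)$, so
\[
\frac d{du}|\zeta|^2\le-\frac12\sum_{j<k}(\zeta_j-\zeta_k)^2=-2|\zeta|^2 .
\]
The gaps thus contract at rate one, and by reversibility their spectral gap is at least one. Therefore
\begin{equation}\label{eq:gap}
\|\hat P_1f-\mu(f)\|_{L^2(\mu)}\le e^{-1}\|f-\mu(f)\|_{L^2(\mu)}\quad\text{for rotation-invariant }f.
\end{equation}

We also need
\begin{equation}\label{eq:ultra}
\|\hat P_1f\|_\infty\le C\|f\|_{L^2(\mu)},
\end{equation}
which follows from Wang's Harnack inequality~\cite{Wang}. To see it here, start two copies at $x$ and $y$ with the same noise. Give the second an extra drift of size $|x-y|\le C$ towards the first. Since $b$ is monotone on $\mathcal W$, they meet by time one. Girsanov's theorem and Cauchy--Schwarz give $|\hat P_1f(y)|^2\le C\hat P_1(f^2)(x)$. Now integrate over $x$.

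\emph{Step 4: conclusion.} Let $\bar Q_t$ be the average of $Q_t$ over the rotations of $\vartheta$. It is rotation-invariant in each argument. Put $q_t=e^{5t/4}\bar Q_t/(\psi\otimes\psi)$, and take norms in $L^2(\mu\otimes\mu)$. We have
\[
\big\|\cE_t/(\psi\otimes\psi)\big\|^2\le C\int_0^{2\pi}\min\{1,e^{-t}/x\}^2x^{2/3}\,dx\le Ce^{-5t/3}.
\]
Since $5/6-0.01>0.8$, taking $u'=0$ in \eqref{eq:markov} gives
\[
\|q_{t+u}-(I\otimes\hat P_u)q_t\|\le Ce^{-0.8t}\qquad(0\le u\le1).
\]
The same holds with the two factors exchanged. So the mean of $q_t$ is $c_*+O(e^{-0.8t})$ for some $c_*$. By \eqref{eq:gap}, the norm $y_t$ of $q_t$ minus its mean in one argument satisfies $y_{t+1}\le e^{-1}y_t+Ce^{-0.8t}$. Using this for both arguments gives $\|q_t-c_*\|\le Ce^{-0.8t}$. Finally, take $u=u'=1$ in \eqref{eq:markov}, average over the rotations of $H$, and apply \eqref{eq:ultra} in each argument.
\end{proof}

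\subsection{Proof of Lemma~\ref{lem:response}}

Assume $|O|=1$, and consider the interfaces that cross $B_R\setminus B_r$. Their number is even. As in \eqref{eq:two}, configurations with fewer than four contribute nothing to $\Pi_RO$. Those with six or more contribute at most $\pi_6(r,R)\le C(r/R)^{5/2}$.

Let $\mathcal A$ be the event that there are exactly four, so that exactly two open clusters cross. Let $\zeta^0$ be the reduced state on $B_R$ given by the connections in the annulus. Let $\zeta^1$ be the same state with the two crossing clusters merged. Let $f\in[-1,1]$ be the $O$-mass of the states on $B_r$ that, together with the annulus, connect these two clusters. The contribution of $\mathcal A$ is
\begin{equation}\label{eq:A}
\E^0\big[\mathbf 1_{\mathcal A}\,f\cdot(\delta_{\zeta^1}-\delta_{\zeta^0})\big].
\end{equation}

Reveal $\partial B_R$, and follow every interface from there until it returns or reaches $B_b$. Do this for $b=R/2,R/4,\dots$, and stop at the first $b$ reached by at most four interfaces. On $\mathcal A$ there are exactly four. The unexplored component $D$ of the origin is then simply connected, and its boundary changes colour exactly at the four tips. We have $\rad D\asymp b$. On $\mathcal A$, the exploration determines $\zeta^0$ and $\zeta^1$, because every other interface from $\partial B_R$ has been fully revealed.

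Explore outwards from the inner boundary in the same way, through the radii $a=2r,4r,\dots$. This gives a marked set $H$ with $\capa H\asymp a$, and on $\mathcal A$ it determines $f$. By the six-arm bound, the explorations stop at given radii $a$ and $b$ with probabilities at most $C(r/a)^{5/2}$ and $C(b/R)^{5/2}$.

Fix a large constant $C_0$. If $a>b/C_0$, then for some dyadic $\rho$ six arms cross both $B_\rho\setminus B_r$ and $B_R\setminus B_{C\rho}$. This has probability $O((r/R)^{2.05})$. For fixed $a\le b/C_0$, the explorations are independent and $\mathcal A$ has conditional probability $Q(H,D)$. Since $O$ is rotation-invariant, so is the law of $(H,f)$, and we may replace $Q$ by $\bar Q$.

Now apply Lemma~\ref{lem:hook}. The errors add up to $o(1)$ plus
\[
C\sum_{a,b}(r/a)^{5/2}(a/b)^{2.05}(b/R)^{5/2}\le C(r/R)^{2.05}.
\]
The main term is a function of $H$ times a function of $D$. Extend its sum to all pairs $(a,b)$, running the two explorations in independent configurations. The added terms satisfy the same bound, since $(a/b)^{5/4}\le C(a/b)^{2.05}$ for them. The sum now factorizes. Up to these errors, \eqref{eq:A} is a multiple of
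\[
\Psi_R=\E^0\big[(\rad D)^{-5/4}\psi(\theta)\,(\delta_{\zeta^1}-\delta_{\zeta^0})\,;\ \text{exactly four tips}\big],
\]
which depends on neither $O$ nor $r$. Thus $\dist(\Pi_RO,\R\Psi_R)\le C(r/R)^{2.05}+o(1)$.

Apply this to $O=\Phi_{r'}$, with $R/r'$ fixed and arbitrarily large. By \eqref{eq:flip} and $\xi_4<2.05$, we get $\dist(\Phi_R,\R\Psi_R)\to0$ as $R\to\infty$. So $\R\Psi_R$ may be replaced by $\R\Phi_R$ at a cost $o(1)$. For large $R$ the $o(1)$ terms are below $L^{-2.05}$. \qed

\subsection{Proof of Lemma~\ref{lem:flow}}

\paragraph{The weights.} A label $Z$ is covered by $C\nu_r(Z)$ balls of radius $r$ centred in $Z$. For $R\ge2r$ we have $\Gamma_r(Z)/\Gamma_R(Z)\ge G^s$, where
\begin{equation}\label{eq:G}
G=\prod_e\Big(1+\frac{\min\{R,|e|\}}{4r}\Big)\ge\max\Big\{e^{(\nu_r(Z)-1)/5},\ 1+\frac{\min\{R,\diam Z\}}{4r}\Big\}.
\end{equation}
Consequently
\begin{equation}\label{eq:w}
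e^{\nu_r(Z)/5}\,\Gamma_R(Z)\le C\Gamma_r(Z),\qquad
\nu_r(Z)^2\,\Gamma_R(Z)\le C\Gamma_r(Z)\Big(1+\frac{\min\{R,\diam Z\}}r\Big)^{-s'} .
\end{equation}
If $B(Z,R)$ meets $B(Z',R)$, joining the two trees gives
\begin{equation}\label{eq:sub}
\Gamma_R(Z\cup Z')\le3^s\,\Gamma_R(Z)\Gamma_R(Z').
\end{equation}

\paragraph{The nonlinear part.} Give a piece $O$ the weight $w(O)=3^s|O|\Gamma_R(Z^+)$, and fix a label $W$. At most $CR^2\nu_R(W)\nu_R(Z^+)$ translates of a piece have a new support that meets $B(W,R)$. By translation invariance and \eqref{eq:w}, the pieces meeting $B(W,R)$ satisfy
\[
\sum w(O)\,e^{\nu_R(Z^+)/10}\le y\,\nu_R(W),\qquad y=CL^2\|K\|.
\]
Suppose $y\le1/10$. Consider the families of pieces all of whose connected components meet $B(W,R)$. Each has a spanning tree rooted at $W$. By induction on the depth of the tree, the sum of $\prod w(O)$ over these families is at most $e^{y\nu_R(W)}$. Omitting the empty family, we get
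\begin{equation}\label{eq:tree}
\sum\prod w(O)\le C_L\|K\|\,e^{\nu_R(W)/5}.
\end{equation}
In a family of two or more pieces in \eqref{eq:step}, take $W$ to be the new label of one of them. Then \eqref{eq:w}--\eqref{eq:tree} give
\begin{equation}\label{eq:nonlin}
\|K'-TK\|\le C_L\|K\|^2 .
\end{equation}

\paragraph{The linear part.} Let $F_r$ be the gas that assigns a translate of $r^{-2}\Phi_r$ to each singleton, and zero to every other label. It has norm one. By \eqref{eq:flip}, $TF_r=\Lambda F_R$ with $\Lambda\asymp L^2\pi_4(r,R)$, so $\Lambda\ge4$ for large $L$. We claim that, for $r$ large in terms of $L$,
\begin{equation}\label{eq:lin}
\dist(TK,\R F_R)\le CL^{2-\omega}\|K\|,
\end{equation}
with $C$ independent of $L$.

First let $\diam Z>R/10$. By \eqref{eq:two} and BK, the reduction multiplies $|K(Z)|$ by at most $C\nu_r(Z)^2\pi_1(r,R)^2$. By \eqref{eq:w}, these labels contribute at most
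\[
CL^2L^{-s'}\pi_1(r,R)^2\|K\|\le CL^{2-\omega}\|K\|
\]
to the norm of $TK$. This is where $\alpha>91/24$ enters.

Next consider the pieces with new label $\{0\}$, and sort them by $\rho=r+\diam Z$. Let $O_\rho$ be the sum of $\Pi_{2\rho}O$ over the pieces $O$ with a given $\rho$. It is a rotation-invariant defect on $B_{2\rho}$. By \eqref{eq:two}, BK and \eqref{eq:w},
\[
|O_\rho|\le C\sum_O|O|\,\nu_r(Z)^2\pi_1(r,\rho)^2\le C(r/\rho)^\omega\sum_O|O|\,\Gamma_r(Z).
\]
Lemma~\ref{lem:response} now gives $\dist(\Pi_RO_\rho,\R\Phi_R)\le CL^{-\omega}\sum_O|O|\Gamma_r(Z)$. Added over $\rho$, the last sum is at most $r^{-2}\|K\|$. This proves \eqref{eq:lin}. Fix $L$ so large that $CL^{2-\omega}\le1/8$, and then fix $r_0$.

\paragraph{The choice of $p$.} Since $s<\alpha-2$, the sum $\sum_yd(0,y)^{-\alpha}\Gamma_{r_0}(\{0,y\})$ is bounded. The argument for \eqref{eq:tree} thus applies to the elementary terms and gives
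\begin{equation}\label{eq:init}
\|K_0-c_0(p-\tfrac12)F_{r_0}\|\le C\big(\beta+(p-\tfrac12)^2\big),\qquad c_0=r_0^2|\Pi_{r_0}\nabla|>0 .
\end{equation}

Choose a linear functional $\ell_k$ of norm one with $\ell_k(\Phi_{r_k})=1$, and put
\[
u_k=r_k^2\,\ell_k\big(K_k(\{0\})\big),\qquad v_k=\|K_k-u_kF_{r_k}\|.
\]
The defect $K_k(\{0\})$ involves only elementary terms inside $B_{r_k}$. So $u_k$ is the same polynomial in $p$ on every torus with $k\le k_n$. While $\|K_k\|$ is small, \eqref{eq:nonlin} and \eqref{eq:lin} give
\[
v_{k+1}\le\tfrac14v_k+C\|K_k\|^2,\qquad|u_{k+1}-\Lambda_ku_k|\le L^2v_k+C\|K_k\|^2,\qquad\Lambda_k\ge4 .
\]

Let $\varepsilon_k=A\beta2^{-k}$, with $A$ large and then $\beta$ small. We construct nested compact intervals $I_k$ of values of $p$ such that $u_k$ maps $I_k$ onto $[-L^2\varepsilon_k,L^2\varepsilon_k]$, and $v_k\le\varepsilon_k$ on $I_k$ for every torus with $k\le k_n$. By \eqref{eq:init}, such an interval $I_0$ exists within distance $O(\beta)$ of $1/2$. On $I_k$ we have $v_{k+1}\le\varepsilon_k/4+C\varepsilon_k^2\le\varepsilon_{k+1}$. Where $u_k=\pm L^2\varepsilon_k$, we have $\pm u_{k+1}\ge2L^2\varepsilon_k$. The intermediate value theorem gives $I_{k+1}$, independently of $n$. Any $p_*\in\bigcap_kI_k$ has the required property. \qed

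\subsection{Proof of Lemma~\ref{lem:points}}

Attach to each $x_i$ a \emph{terminal}, an extra open vertex adjacent only to $x_i$. Then $\tau$ is the probability of the event $\mathcal X$ that all terminals are connected. Reductions treat terminals like boundary sites.

We repeat the construction of the gases, with each terminal as one more elementary term. It is always present and has label $\{x_i\}$. Connected families without terminals produce the same $K_k$ as before. Those containing exactly the terminals in a set $I\ne\emptyset$ produce signed measures $S^I_k(Z)$, which we call \emph{sources}. In each step a source is a single piece and keeps its label, with one exception: if $I=\{i\}$ and $\diam Z\le R/10$, its new label is $\{x_i\}$. When $|I|=1$ we also discard, after each reduction, the states in which the terminal is not wired to the boundary. They cannot contribute to $\mathcal X$. For every $k\le k_n$,
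\begin{equation}\label{eq:tau}
\tau=\sum\Big[\bigotimes_IS_k^I(Z_I)\otimes\bigotimes_jK_k(Z_j)\otimes\PP^0\Big](\mathcal X),
\end{equation}
where the sets $I$ partition $\{1,\dots,m\}$ and all supports are disjoint.

Put $\|S\|=\sum_Z|S(Z)|\Gamma_r(Z)$, and write $T$ again for the step applied to one piece alone. Below, $o(\cdot)$ refers to $k\to\infty$ and is uniform in $n$ and in the points.

\paragraph{One terminal.} Write $S_k=S_k^{\{i\}}$. Let $S_k^0$ be its value for $\beta=0$ and $p=1/2$. It is carried by the label $\{x_i\}$ and has norm $\asymp\pi_1(r_k)$. We claim that
\begin{equation}\label{eq:one}
\|S_k-\kappa S_k^0\|=o(\pi_1(r_k))\qquad\text{for some }\kappa=1+O(\beta).
\end{equation}

By \eqref{eq:tree} and Lemma~\ref{lem:flow}, we have $S_0=S_0^0+E_0$ and $S_j=TS_{j-1}+E_j$, with $\|E_0\|\le C\beta$ and $\|E_j\|\le C\beta2^{-j}\|S_{j-1}\|$. Thus $S_k=S_k^0+\sum_{j\le k}T^{k-j}E_j$. A state with label $Z$ at scale $r_j$ survives to scale $r_k$ only if an open arm leaves its support. This has probability at most $C\nu_{r_j}(Z)\pi_1(r_j,r_k)$. By \eqref{eq:w}, $T^{k-j}$ multiplies the norm carried by $Z$ by at most
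\begin{equation}\label{eq:arm}
C\,\pi_1(r_j,r_k)\big(1+\min\{r_k,\diam Z\}/r_j\big)^{-s'} .
\end{equation}
Quasi-multiplicativity and Gronwall's inequality now give $\|S_k\|\le C\pi_1(r_k)$ and $\|T^{k-j}E_j\|\le C\beta2^{-j}\pi_1(r_k)$.

Fix $j$, a label and a state $\xi$, and consider them in the plane. Let $\gamma$ be the innermost open circuit around the support. Let $\gamma'$ be the outermost open circuit around $x_i$ within distance $r_k^{1/2}$. Condition on survival, which is an increasing event. By Harris and RSW, $\gamma$ is tight, and $\gamma'$ is at distance at least $r_k^{1/4}$ from $x_i$ with probability $1-o(1)$. Given $\gamma'$, the reduced state depends on its interior only through whether the terminal is connected to $\gamma'$. Decomposing this last event according to $\gamma$ and using Fact~\ref{fact:ratio}, we get
\[
|T^{k-j}\delta_\xi-c(\xi)S_k^0|=o(\pi_1(r_k)),\qquad 0\le c(\xi)\le C\nu_{r_j}(Z)/\pi_1(r_j).
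\]

Define $\kappa_n$ as one plus the integral of $c(\xi)$ against $\sum_{j\le k_n}E_j$, over labels of diameter at most $n/10$. Then $\kappa_n=1+O(\beta)$. Large $j$ and large diameters contribute uniformly little, by \eqref{eq:w} and \eqref{eq:arm}, and only finitely many states remain. So \eqref{eq:one} holds with $\kappa_n$ in place of $\kappa$. But $S_k(\{x_i\})$ does not depend on $n$ as long as $k\le k_n$. Hence $\kappa_n$ converges, and \eqref{eq:one} holds with its limit.

\paragraph{Several terminals.} Let $k_*$ be the last index with $r_k\le\delta N/10$. We claim that
\begin{equation}\label{eq:many}
\|S^I_k\|=o\big(\pi_1(r_k)^{|I|}\big)\qquad\text{for }|I|\ge2\text{ and }k\le k_* .
\end{equation}
Let $r=r_k$ and $R=r_{k+1}\le r_{k_*}$, so that the balls $B(x_i,R)$ are disjoint. The spanning tree of a label of $S^I_k$ contains, for each $i\in I$, a path from $x_i$ to the outside of its ball. An edge belongs to at most two of these paths. So $G\ge(L/4)^{|I|/2}$ in \eqref{eq:G}. Since $\xi_1<1/2$, for $L$ large we get
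\[
\|TS^I_k\|\le\tfrac12\big(\pi_1(R)/\pi_1(r)\big)^{|I|}\|S^I_k\|.
\]

Any other family contributing to $S^I_{k+1}$ consists of sources whose index sets partition $I$, and possibly pieces of $K_k$. Suppose it contains pieces of $K_k$. Then \eqref{eq:tree}, applied around each source, and \eqref{eq:sub} bound the contribution by $C2^{-k}$ times the product of the norms of the sources.

Suppose it does not. Then it has at least two sources, and their labels are not all singletons, because the balls $B(x_i,R)$ are disjoint. By \eqref{eq:one} and induction on $|I|$, this contribution is $o(\pi_1(r_k)^{|I|})$.

So $y_k=\|S^I_k\|/\pi_1(r_k)^{|I|}$ satisfies $y_0\le C$ and $y_{k+1}\le(\frac12+C2^{-k})y_k+o(1)$. This proves \eqref{eq:many}.

\paragraph{The remaining scales.} At scale $r_{k_*}\asymp N$, regard the product of all sources in \eqref{eq:tau} as one source $\bar S$, labelled by the union of their labels. The weight $\Gamma$ of the union is at most a constant times the product of the weights, since the points are within distance $O(r_{k_*})$. By \eqref{eq:one} and \eqref{eq:many},
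\[
\Big\|\bar S-\kappa^m\bigotimes_iS^0_{k_*}\Big\|=o(\pi_1(N)^m).
\]
Put $\langle S\rangle=\sum_Z[S(Z)\otimes\PP^0](\mathcal X)$. Then $\langle\bar S\rangle=\kappa^m\tau^0+o(\pi_1(N)^m)$.

Continue the iteration up to $k_n$ with this one source. The map $T$ preserves $\langle\cdot\rangle$ and does not increase the norm. By \eqref{eq:tree}, step $k$ adds an error of relative norm $O(2^{-k})$. At the last scale $\sum_Z|K_{k_n}(Z)|\le C2^{-k_n}$, so dropping the gas from \eqref{eq:tau} costs the same relative error. Therefore
\[
\tau=\langle\bar S\rangle+O(2^{-k_*})\|\bar S\|=\kappa^m\tau^0+o(\pi_1(N)^m).
\]
By RSW and Harris, $\tau^0\ge c\,\pi_1(N)^m$, and the lemma follows. \qed

\subsection{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:size}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $p=p_*$, fix the points, and let $n\to\infty$. Critical planar clusters are finite, so $\tau^0$ converges to its value in the plane. Every connection uses a finite path, so the planar value of $\tau$ is at most the lower limit of its values on tori. By Lemma~\ref{lem:points}, $\tau(0,x)\to0$ in the plane as $x\to\infty$.

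An infinite cluster would be unique~\cite{GKN}, and by Harris it would keep $\tau(0,x)$ bounded away from zero. So all clusters are finite and $p_*\le p_c$. The probability that the cluster of $x_1$ equals a given finite set converges as $n\to\infty$. Hence $\tau$ also converges, and the formula holds for $n=\infty$. In particular $\sum_x\tau(0,x)=\infty$, and Lemma~\ref{lem:sharp} gives $p_*=p_c$. Finally $p_c\le1/2$ by monotonicity.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:size}]
Let $M_n=n^2\pi_1(n)$ and $Y=\sum_\cC|\cC|^2$. Theorem~\ref{thm:main} with $m=2$ and $m=3$ gives $\E Y\le CM_n^2$ and $\E\sum_\cC|\cC|^3\ge cM_n^3$. The upper tail follows from Markov's inequality. By BK and Lemma~\ref{lem:four}, $\E Y^2\le CM_n^4$. Also
\[
\sum_\cC|\cC|^3\le\eta M_nY+\mathbf 1\{|\cC_1|>\eta M_n\}\,Y^{3/2}.
\]
For small $\eta$, H\"older's inequality gives the lower bound.
\end{proof}

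\section{The case $\alpha<91/24$}\label{sec:below}

We prove Theorem~\ref{thm:below}. As in~\cite{H22}, we set aside some long bridges near the origin, and show that clusters that are too large would keep growing when these bridges are restored. By left continuity, it is enough to obtain a bound that is uniform over $p\in[p_c/2,p_c)$.

Write the bridge probabilities as $1-e^{-J(x,y)}$, with $J(x,y)\ge\beta|x-y|^{-\alpha}$. We may allow bridges between adjacent sites, since they have no effect. Let $\PP^r$ be the model with $J(x,y)$ reduced by $\beta(r+|x|+|y|)^{-\alpha}$. Its translate by $z$ is dominated by $\PP^R$ whenever $r+2|z|\le R$. Put $V(r)=\E^r\sum_\cC|\cC\cap B_r|^2$.

\begin{lemma}\label{lem:V}
$V(r)\le Cr^\alpha$ for all $r\ge1$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:four}, $\E^r\sum_\cC|\cC\cap B_r|^4\le C_1V(r)^2$. Let $M^2=2C_1V(r)$, and let $Y_x=\min\{M,|\cC(x)\cap B_r|\}$, where $\cC(x)$ is the cluster of $x$. Then $\sum_{x\in B_r}\E^rY_x\ge V(r)/2$.

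Let $R=10kr$. Place $ck^2$ disjoint translates of $B_r$ in $B_{2kr}$, and define $Y_x$ in each of them. The last inequality holds in each translate under $\PP^{R/2}$. Passing to $\PP^R$ adds an intensity at least $cR^{-\alpha}$ to every pair in $B_R$. For $x,y$ in different translates, Harris' inequality gives
\[
\PP^R(x\lr y)\ge\E^{R/2}\big[1-e^{-cY_xY_yR^{-\alpha}}\big]\ge c\min\{R^{-\alpha},M^{-2}\}\,\E^{R/2}[Y_x]\,\E^{R/2}[Y_y].
\]
Hence $V(R)\ge ck^4V(r)\min\{1,V(r)R^{-\alpha}\}$. Since $\alpha<4$, we can fix $k$ with $ck^4\ge(10k)^\alpha$. If $V(r)\ge(10kr)^\alpha$, then the same inequality holds with $R$ in place of $r$, and so at arbitrarily large scales. This is impossible, since $V(r)=O(r^2)$ for $p<p_c$ by Lemma~\ref{lem:sharp}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:below}]
Averaging over translations by $z\in B_\rho$, we get for every $x\in B_\rho$
\[
\sum_{y\in B_\rho}\PP^\rho(x\lr y)\le C\rho^{-2}V(3\rho)\le C\rho^{\alpha-2}.
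\]
Passing from $\PP^\rho$ to $\PP^{2\rho}$ adds an intensity at most $C\rho(\rho+|a|+|b|)^{-\alpha-1}$ to the pair $a,b$. Apply BK, and sort the pairs by the dyadic size $\rho'$ of $\rho+|a|+|b|$. For $x\in B_\rho$,
\[
\PP^{2\rho}(0\lr x)-\PP^\rho(0\lr x)\le C\sum_{\rho'\ge\rho}\rho\,(\rho')^{-\alpha-1}(\rho')^{2\alpha-4}\le C\rho^{\alpha-4}.
\]
Sum this over $\rho=r,2r,4r,\dots$ and over $x\in B_r$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BB} J. B\"aumler and N. Berger. Isoperimetric lower bounds for critical exponents for long-range percolation. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 60, 2024.
\bibitem{BCPTZ} L. Becchetti, A. Clementi, F. Pasquale, L. Trevisan and I. Ziccardi. Bond percolation in small-world graphs with power-law distribution. arXiv:2205.08774.
\bibitem{BRRZ} C. Behan, L. Rastelli, S. Rychkov and B. Zan. A scaling theory for the long-range to short-range crossover and an infrared duality. \emph{J. Phys. A} 50, 2017.
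\bibitem{Bis} M. Biskup. On the scaling of the chemical distance in long-range percolation models. \emph{Ann. Probab.} 32, 2004.
\bibitem{BY} D. Brydges and H.-T. Yau. Grad $\varphi$ perturbations of massless Gaussian fields. \emph{Comm. Math. Phys.} 129, 1990.
\bibitem{Cam} F. Camia. Conformal covariance of connection probabilities and fields in 2D critical percolation. \emph{Comm. Pure Appl. Math.} 77, 2024.
\bibitem{CN6} F. Camia and C. M. Newman. Two-dimensional critical percolation: the full scaling limit. \emph{Comm. Math. Phys.} 268, 2006.
\bibitem{CN7} F. Camia and C. M. Newman. Critical percolation exploration path and $\mathrm{SLE}_6$: a proof of convergence. \emph{Probab. Theory Related Fields} 139, 2007.
\bibitem{Car} J. Cardy. Stochastic Loewner evolution and Dyson's circular ensembles. \emph{J. Phys. A} 36, 2003.
\bibitem{CS} L.-C. Chen and A. Sakai. Critical two-point functions for long-range statistical-mechanical models in high dimensions. \emph{Ann. Probab.} 43, 2015.
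\bibitem{DCT} H. Duminil-Copin and V. Tassion. A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model. \emph{Comm. Math. Phys.} 343, 2016.
\bibitem{FMN} M. E. Fisher, S.-k. Ma and B. G. Nickel. Critical exponents for long-range interactions. \emph{Phys. Rev. Lett.} 29, 1972.
\bibitem{GKN} A. Gandolfi, M. S. Keane and C. M. Newman. Uniqueness of the infinite component in a random graph with applications to percolation and spin glasses. \emph{Probab. Theory Related Fields} 92, 1992.
\bibitem{GPS} C. Garban, G. Pete and O. Schramm. Pivotal, cluster, and interface measures for critical planar percolation. \emph{J. Amer. Math. Soc.} 26, 2013.
\bibitem{Gla} N. Gladkov. Percolation inequalities and decision trees. arXiv:2408.08457.
\bibitem{GMQ} E. Gwynne, J. Miller and W. Qian. Conformal invariance of $\mathrm{CLE}_\kappa$ on the Riemann sphere for $\kappa\in(4,8)$. \emph{Int. Math. Res. Not.}, 2021.
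\bibitem{HL} V. O. Healey and G. F. Lawler. $N$-sided radial Schramm--Loewner evolution. \emph{Probab. Theory Related Fields} 181, 2021.
\bibitem{H22} T. Hutchcroft. Sharp hierarchical upper bounds on the critical two-point function for long-range percolation on $\mathbb Z^d$. arXiv:2202.07634.
\bibitem{H24} T. Hutchcroft. Pointwise two-point function estimates and a non-perturbative proof of conditional critical exponent values for long-range percolation. Preprint, 2024.
\bibitem{H25} T. Hutchcroft. Critical long-range percolation II: Low effective dimension. arXiv:2508.18808.
\bibitem{KS} A. Kemppainen and S. Smirnov. Random curves, scaling limits and Loewner evolutions. \emph{Ann. Probab.} 45, 2017.
\bibitem{Kes} H. Kesten. The incipient infinite cluster in two-dimensional percolation. \emph{Probab. Theory Related Fields} 73, 1986.
\bibitem{Kle} J. Kleinberg. Navigation in a small world. \emph{Nature} 406, 2000.
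\bibitem{LSW1} G. F. Lawler, O. Schramm and W. Werner. Values of Brownian intersection exponents I and II. \emph{Acta Math.} 187, 2001.
\bibitem{LSW2} G. F. Lawler, O. Schramm and W. Werner. One-arm exponent for critical 2D percolation. \emph{Electron. J. Probab.} 7, 2002.
\bibitem{LXFD} Z. Liu, T. Xiao, Z. Fan and Y. Deng. Two-dimensional percolation with algebraically decaying interactions II: Critical exponents in the long-range regime. arXiv:2608.20750.
\bibitem{Nol} P. Nolin. Near-critical percolation in two dimensions. \emph{Electron. J. Probab.} 13, 2008.
\bibitem{Sak} J. Sak. Recursion relations and fixed points for ferromagnets with long-range interactions. \emph{Phys. Rev. B} 8, 1973.
\bibitem{Smi} S. Smirnov. Critical percolation in the plane: conformal invariance, Cardy's formula, scaling limits. \emph{C. R. Acad. Sci. Paris} 333, 2001.
\bibitem{SW} S. Smirnov and W. Werner. Critical exponents for two-dimensional percolation. \emph{Math. Res. Lett.} 8, 2001.
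\bibitem{Wang} F.-Y. Wang. Logarithmic Sobolev inequalities on noncompact Riemannian manifolds. \emph{Probab. Theory Related Fields} 109, 1997.
\bibitem{Zhan} D. Zhan. Two-curve Green's function for 2-SLE: the interior case. \emph{Comm. Math. Phys.} 375, 2020.
\end{thebibliography}

\appendix

\section{Omitted proofs}

\subsection{Proof of Lemma~\ref{lem:four}}

We may assume that the graph is finite. Since $\tau(x,x)=p$, we may also assume that the points are distinct. If two vertex-disjoint open paths pair up the points, BK applies.

Otherwise a minimal open tree containing the points is a star, whose centre $v$ may be one of them. Removing $v$ separates the legs in the whole configuration, because a shortest connection between two legs would give a disjoint pairing. In this case we use a search argument in the spirit of~\cite{Gla}.

Run a depth-first search from $x_1$, testing each edge before its far end, and stop on reaching another point $x_j$. The search stops inside the first new leg component that it enters, so it has tested nothing on the legs of the remaining points $x_k,x_l$. Resample all tested variables. The new configuration has the original law and is independent of the search. It connects $x_k$ to $x_l$ if $v$ is open again, which happens with probability $p$. So this case, with a given $j$, has probability at most $\tau(x_1,x_j)\tau(x_k,x_l)/p$. \qed

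\subsection{Proof of Lemma~\ref{lem:sharp}}

We follow~\cite{DCT}. Let $q_{xy}$ be the probability that $x,y$ are adjacent in the small-world graph. For finite $U\ni0$ put
\[
\varphi(U)=\sum_{x\in U,\,y\notin U}\PP(0\lr x\text{ in }U)\,q_{xy}.
\]
If $\varphi(U)<1$ for some $U$, then BK gives $\sum_x\tau(0,x)<\infty$. So suppose that $\varphi\ge1$ at $(p,\beta)$, and hence at all larger parameters.

Declare all sites outside a finite box open. Let $\mathcal K$ be the set of sites connected to them, and let $f=\PP(0\in\mathcal K)$. Let $U$ be the set of sites neither in $\mathcal K$ nor adjacent to it. Condition on $\mathcal K$ and on $U\ni0$. The configuration in $U$ is unbiased; let $\cC$ be the cluster of $0$ in it.

Each pair $x\in\cC$, $y\in\mathcal K$ is an absent pivotal bridge. Each $y\notin U\cup\mathcal K$ is closed, and it is pivotal with conditional probability at least $c\sum_{x\in\cC}q_{xy}$. Russo's formula gives
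\[
(\partial_p+\partial_\beta)f\ge c\,\PP(0\in U)=c\,(1-f/p).
\]
So there is an infinite cluster at $(p+h,\beta+h)$ for every small $h>0$.

On any graph, bond percolation with parameter $\lambda$ percolates whenever site percolation with parameter $\lambda$ does. Taking $\lambda=\beta/(\beta+h)$, there is therefore an infinite cluster at $((p+h)/\lambda,\beta)$. Letting $h\to0$ gives $p\ge p_c$. \qed

\section{Conformal Tools}

The \emph{conformal type} of a marked ring is the modulus and the angles of the marks of a conformally equivalent round annulus. The angles are defined up to a common shift.

\begin{lemma}\label{lem:ring}
There is a continuous function of the conformal type that tends to zero when two marks collide, and that differs from $Q(H,D)$ by $o(1)$. This is uniform over marked rings with $t\ge t_0$, as $r\to\infty$ with $R/r$ bounded.
\end{lemma}

\begin{proof}
Rescale by $1/r$. By compactness it suffices to consider a sequence along which the conformal types converge and the inverse uniformizing maps converge locally uniformly. We must show that $Q$ has a limit depending only on the limiting type.

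We measure lengths in the round annulus. A half-annulus centred on its boundary corresponds to a conformal rectangle in $D\setminus H$. Alternating crossings of a rectangle are counted by the traversals of an exploration path started at a corner. By Fact~\ref{fact:conf}(a), the half-plane arm bounds therefore hold for these rectangles in the limit, however rough the boundary is. If two marks merge, the arc between them is unlikely to send out an arm, and $Q\to0$.

Otherwise, recolour a collar of width $\eta$ along the boundary with the colour of the nearest arc. Do so one segment of length $\eta$ at a time, leaving the $2\eta^{1/4}$-neighbourhoods of the marks to the end. A segment can change the event only if three alternating arms go from it to distance $\eta^{1/4}$. The neighbourhood of a mark can change it only if two arms of opposite colours go to a distance of order one. In the limit the total probability is $O(\eta^{-1}\eta^{3/2}+\eta^{1/4})$.

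The remaining ring converges to one with analytic boundary, and its uniformizing map extends to a neighbourhood of its closure. Use this map to glue the ring, with its hole filled in, to the round annulus with its exterior filled in. The result is a Riemann sphere. Uniformizing it writes the map as a composition of two conformal maps, each defined on a simply connected domain of the sphere. By Fact~\ref{fact:conf}(b), the limiting probability equals that of the round annulus with its collars removed. Now let $\eta\to0$.
\end{proof}

\begin{lemma}\label{lem:dist}
For $t\ge t_0$, the conformal type of $D\setminus H$ is $(t,\vartheta,\theta)+O(e^{-t})$.
\end{lemma}

\begin{proof}
Put $a=\capa H$, $b=\rad D$ and $\epsilon=a/b=e^{-t}$. Let $u=\log(b\phi(z)/z)$ and $v=\log(a\tilde\phi(z)/z)$. By Koebe's estimates, $u=O(|z|/b)$ for $|z|\le b/8$, and $v=O(a/|z|)$ for $|z|\ge8a$.

Let $f$ map $D\setminus H$ onto $\{e^{-t^*}<|w|<1\}$. The function
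\[
h=\log(f/\phi)-v=\log(e^tf/\tilde\phi)-u
\]
is single-valued and holomorphic. Its real part is $O(\epsilon)$ on the outer boundary and $t-t^*+O(\epsilon)$ on the inner one. The mean of $h\circ f^{-1}$ is the same on all concentric circles. Hence $t^*=t+O(\epsilon)$, and $\operatorname{Re}h=O(\epsilon)$ everywhere. Multiply $f$ by a unimodular constant so that this mean is real.

In the collar $|f|>1/2$ we have $|z|\ge cb$, and so $v=O(\epsilon)$. There the function $\log(f/\phi)\circ f^{-1}$ has real part $O(\epsilon)$ and mean $O(\epsilon)$, and its real part vanishes on the unit circle. By Schwarz reflection the function is $O(\epsilon)$ on that circle. This bounds the displacement of the outer marks. The inner marks are treated in the same way after an inversion.
\end{proof}

\end{document}
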